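# Path following for sufficient LCPs in $O(\sqrt{n(1+\kappa)}\,L)$ Newton steps, and a matching lower bound on its rate

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the textbook short-step interior point method halves the gap of a $P_*(\kappa)$ linear complementarity problem in $O(\sqrt{n(1+\kappa)})$ Newton steps. The best previous bound, due to Ma, Végh and Vladu, is $O(\min\{\sqrt n(1+\kappa),\,n^{9/8}\sqrt{1+\kappa}\})$. It follows that a sufficient LCP of encoding length $L$ can be solved exactly with $O(\sqrt{n(1+\kappa)}\,L)$ linear system solves, without knowing $\kappa$. We also show that the new rate of gap reduction is optimal, up to a constant factor and jointly in $n$ and $\kappa$, among all methods that follow a polygonal path in an $\ell_\infty$-neighborhood of the central path.

## 1. Introduction

Given $M\in\mathbb R^{n\times n}$ and $q\in\mathbb R^n$, the linear complementarity problem $\mathrm{LCP}(M,q)$ asks for $x,s$ with
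$$s=Mx+q,\qquad x,s\ge0,\qquad x^\top s=0 .$$
A pair with $s=Mx+q$ and $x,s>0$ is *strictly feasible*. Products, quotients and powers of vectors are taken coordinatewise, and $\mathbf 1$ is the all-ones vector.

The matrix $M$ belongs to $P_*(\kappa)$, for $\kappa\ge0$, if
$$v^\top Mv+4\kappa\sum_i\max\{v_i(Mv)_i,0\}\ \ge\ 0\qquad\text{for all }v\in\mathbb R^n. \tag{1}$$
The least such $\kappa$ is the *handicap* $\hat\kappa(M)$. The matrices of finite handicap are exactly the sufficient matrices [Va]. They include all monotone matrices and all $P$-matrices.

### 1.1 Previous results

Kojima, Megiddo, Noma and Yoshise [KMNY] introduced $P_*(\kappa)$ and gave an interior point method whose iteration count is linear in $\kappa$. For three decades the best bound was $O(\sqrt n(1+\kappa))$ iterations per halving of the gap $x^\top s$; see also [Mi].

Ma, Végh and Vladu [MVV] recently obtained the first sublinear dependence on $\kappa$. With $\kappa=\hat\kappa(M)$, their main theorem solves a rational instance of encoding length $L$ using
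$$O\Big(\min\big\{\sqrt n(1+\kappa),\ n^{9/8}\sqrt{1+\kappa}\big\}\cdot\big(L+\log(2+\kappa)\big)\Big) \tag{2}$$
linear system solves and $O(\log(2+\kappa))$ linear programs. To our knowledge this is the best known bound in terms of $n$ and $\kappa$. In a footnote in their Section 6, they suggest that $\widetilde O(n\sqrt{1+\kappa})$ iterations should be attainable.

In a different direction, E.-Nagy and Végh [EV] use the ellipsoid method to replace $\hat\kappa(M)$ by the best handicap of a row rescaling of $M$, at the price of larger polynomial factors.

### 1.2 New results

As in [MVV], we count solves of linear systems of dimension $O(n)$, in exact arithmetic. All other work is $O(n^2)$ arithmetic operations per solve.

**Theorem 1.** There is a deterministic algorithm that, given a sufficient matrix $M\in\mathbb Q^{n\times n}$ and $q\in\mathbb Q^n$ of total encoding length $L$, finds a solution of $\mathrm{LCP}(M,q)$ or correctly reports that none exists. It uses
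$$O\Big(\sqrt{n(1+\hat\kappa(M))}\;L\Big)$$
linear system solves and needs no bound on $\hat\kappa(M)$ as input.

This improves (2) by the factor $\min\{\sqrt{1+\kappa},n^{5/8}\}$, and it improves the bound suggested in [MVV] by $\sqrt n$. It also removes the $\log(2+\kappa)$ term and the linear programs.

The underlying method is the classical one. Fix $\delta>0$. Given a strictly feasible pair $(x,s)$ and $\mu>0$, an iteration of the **short-step method** first replaces $\mu$ by $\mu/(1+\delta)$. It then moves to $(x+\Delta x,s+\Delta s)$, where
$$s\,\Delta x+x\,\Delta s=\mu\mathbf 1-xs,\qquad \Delta s=M\Delta x. \tag{3}$$
In [MVV] the coefficient $s$ of $\Delta x$ is replaced by $\mu/x$. Our analysis covers both versions.

We express the rate through a finer parameter than the handicap:
$$\chi(M)=\sup_D\big\|(I+DMD)^{-1}\big\|_{\infty\to\infty}.$$
Here $D$ ranges over positive diagonal matrices, and $\chi(M)=\infty$ if some $I+DMD$ is singular. Lemma 4 shows that $\chi(M)\le\sqrt{n(1+2\kappa)}$ for $M\in P_*(\kappa)$.

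For $0<\theta\le1\le\Theta$, let $\mathcal N(\theta,\Theta)$ be the set of strictly feasible pairs with
$$\theta\bar\mu\le x_is_i\le\Theta\bar\mu\quad\text{for all }i,\qquad\text{where }\bar\mu=x^\top s/n .$$

**Theorem 2.** Let $\chi=\chi(M)<\infty$ and $0<\delta\le1/(1200\chi)$. Start either version of the short-step method from a strictly feasible pair and a parameter $\mu$ with $\|\mathbf 1-xs/\mu\|_\infty\le1/(1200\chi)$. Then every iterate is well defined, is strictly feasible, and satisfies
$$\|\mathbf 1-xs/\mu\|_\infty\le 1/200 .$$
The segments joining consecutive iterates lie in $\mathcal N(\frac12,2)$.

In particular, for $M\in P_*(\kappa)$ the choice $\delta=1/(1200\sqrt{n(1+2\kappa)})$ reduces the gap by any factor $\Gamma\ge2$ in $O(\sqrt{n(1+\kappa)}\log\Gamma)$ iterations.

No choice of directions or step lengths within such a neighborhood does better in the worst case.

**Theorem 3.** Let $\kappa\ge0$ and $0<\theta\le1\le\Theta$, and put $\Lambda=\sqrt{n(1+\kappa)\theta/\Theta}$. Suppose that $\Lambda\ge40$, and let $T$ be a positive integer with $T\log_2\Lambda\le n/2$. Then there are a unit lower triangular $n\times n$ matrix $M\in P_*(\kappa)$ and a vector $q\in\mathbb R^n$ with the following property. Every polygonal path in $\mathcal N(\theta,\Theta)$ from a point with $\bar\mu\ge1$ to a point with $\bar\mu\le(\theta/225)^T$ has at least $T\Lambda/80$ segments.

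For fixed $\theta,\Theta$ and $\Gamma=(225/\theta)^T$, this lower bound is $\Omega(\sqrt{n(1+\kappa)}\log\Gamma)$, which matches Theorem 2. It covers handicaps from $0$ up to $2^{\Omega(n)}$. Taking $\Theta=n$ gives the usual one-sided wide neighborhood, where the bound is $\Omega(\sqrt\kappa\log\Gamma)$ for large $\kappa$. So the logarithmic dependence on $\kappa$ raised as a hope in [MVV] cannot come from a better rate of gap reduction in these neighborhoods.

Theorem 3 concerns path following only. Its instances are easy to solve by other means, and it does not show that the factor $L$ in Theorem 1 is necessary.

For linear programming, nearly tight lower bounds were obtained from redundant Klee–Minty cubes [DNT, MT]. In particular, [MT] shows that a predictor–corrector method can need $n^{1/2-\varepsilon}$ iterations for a constant-factor reduction of the barrier parameter. The polygonal path model follows [ABGJ].

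### 1.3 Method and credit

From [MVV] we take the use of the matrices $(I+DMD)^{-1}$ and the overall plan. The plan is to find a local norm, used only in the analysis, with three properties: it is not too large, Newton's method converges quadratically in it, and it changes slowly.

Their norm is a weighted Euclidean norm built from Rump's theorem on the sign-real spectral radius, and their estimates lose powers of $n$. We define a different norm, by duality against vector-valued solutions of the transposed Newton system. It has all three properties with constants independent of the dimension (Lemmas 5–7).

The Gaussian projection in Lemma 5 is familiar from semidefinite rounding [GW]. The embedding and rounding in Section 5 follow [KMNY], and guessing the step size by doubling follows [PL, MVV]. The lower bound combines many identical coordinates, as in [DNT], with repeated folding in the spirit of [BN].

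## 2. The parameter $\chi$

Clearly $\chi(DMD)=\chi(M)$ for every positive diagonal $D$. Letting $D\to0$ shows that $\chi(M)\ge1$. The next estimate is standard; [MVV, Theorem 1.1] determines the corresponding spectral norm exactly.

**Lemma 4.** If $M\in P_*(\kappa)$, then $\chi(M)\le\sqrt{n(1+2\kappa)}$.

*Proof.* The matrix $A=DMD$ also satisfies (1). Let $b=(I+A)u$. Since $u_i(Au)_i\le b_i^2/4$, inequality (1) gives $u^\top Au\ge-\kappa\|b\|_2^2$. Hence
$$\|b\|_2^2\ge\|u\|_2^2+2u^\top Au\ge\|u\|_2^2-2\kappa\|b\|_2^2 .$$
So $I+A$ is nonsingular, and $\|u\|_\infty\le\sqrt{1+2\kappa}\,\|b\|_2\le\sqrt{n(1+2\kappa)}\,\|b\|_\infty$. ∎

## 3. A norm adapted to Newton's method

Throughout this section, $A$ is an $n\times n$ matrix with $\chi=\chi(A)<\infty$.

A *test matrix* is a nonzero $Z\in\mathbb R^{n\times k}$, with any number $k\ge1$ of columns. We associate with it
$$Y=(I+A^\top)Z,\qquad \rho_j=\sqrt{|Z_j|^2+|Y_j|^2},\qquad \mathcal E=\sum_j\frac{|Y_j|^2}{\rho_j}.$$
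Here $Z_j$ and $Y_j$ are the $j$th rows, and $|\cdot|$ is Euclidean length. Terms with $\rho_j=0$ are read as $0$. Since $I+A^\top$ is nonsingular, $\mathcal E>0$. For $v\in\mathbb R^n$ define
$$\boxed{\ \|v\|_A=\sup_Z\ \frac{\sum_j|v_j|\,\rho_j}{\mathcal E}\ }$$
where the supremum is over all test matrices.

This is a supremum of weighted $\ell_1$ seminorms. It therefore satisfies the triangle inequality, and
$$\|uv\|_A\le\|u\|_\infty\|v\|_A . \tag{4}$$
The first lemma shows in particular that it is a finite norm.

**Lemma 5 (size).** For every $v$, we have $\|v\|_\infty\le\|v\|_A\le6\chi\|v\|_\infty$.

*Proof.* For the lower bound, take $k=1$ and choose $Z$ so that $Y$ is the $i$th unit vector. Then $\rho_i\ge1$ and $\mathcal E=1/\rho_i\le1$, so $\|v\|_A\ge|v_i|$.

For the upper bound it suffices to show that $\sum_j\rho_j\le6\chi\mathcal E$ for every test matrix.

*Step 1: a deterministic inequality.* Let $\zeta\in\mathbb R^n$ and $\eta=(I+A^\top)\zeta$, and put $B=\{j:|\zeta_j|<2|\eta_j|\}$. We claim that
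$$\|\zeta\|_1\le\sqrt2\,\chi\sum_{j\in B}|\eta_j| . \tag{5}$$

For $j\notin B$, write $\eta_j=t_j\zeta_j$ with $|t_j|\le\frac12$. For $j\in B$, put $t_j=0$. Let $D=\operatorname{diag}((\mathbf 1-t)^{-1/2})$, and let $\eta_B$ be $\eta$ with the entries outside $B$ set to zero. Then $(D^{-2}+A^\top)\zeta=\eta_B$ and $D\eta_B=\eta_B$, so
$$\zeta=D(I+DA^\top D)^{-1}\eta_B .$$
The entries of $D$ are at most $\sqrt2$. By transposition, $\|(I+DA^\top D)^{-1}\|_{1\to1}\le\chi$. This proves (5).

*Step 2: a random projection.* Fix a test matrix $Z$. By appending a zero column we may assume $k\ge2$. Let $g$ be a standard Gaussian vector in $\mathbb R^k$, and apply (5) to $\zeta=Zg$ and $\eta=Yg$.

Fix $j$, and write $a=|Z_j|$ and $b=|Y_j|$. Then $\mathbb E|\zeta_j|=\sqrt{2/\pi}\,a$. If $b=0$, then $j$ is never in $B$, so suppose $b>0$.

Project $g$ onto a plane containing $Z_j$ and $Y_j$. Use polar coordinates $(R,\varphi)$ in this plane, measuring the angle from $Z_j$ if $a>0$. Then $R$ and $\varphi$ are independent, $\varphi$ is uniform, and $\mathbb ER=\sqrt{\pi/2}$. Moreover
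$$|\zeta_j|=aR|\cos\varphi|,\qquad|\eta_j|\le bR .$$

Thus $j\in B$ implies $a|\cos\varphi|<2b$. This last event depends only on $\varphi$. Since $\frac2\pi\arcsin t\le t$ on $[0,1]$, its probability is at most $p=\min\{1,2b/a\}$, where $p=1$ if $a=0$. We have $p^2(a^2+b^2)\le5b^2$, that is, $p\le\sqrt5\,b/\rho_j$. Therefore
$$\mathbb E\big[|\eta_j|\,1_{j\in B}\big]\le\sqrt{\frac\pi2}\;bp\le\sqrt{\frac{5\pi}2}\;\frac{|Y_j|^2}{\rho_j}.$$

Taking expectations in (5) gives
$$\sum_j|Z_j|\le\frac{\pi\sqrt{10}}2\,\chi\,\mathcal E\le5\chi\,\mathcal E .$$
Finally, $\rho_j=|Z_j|^2/\rho_j+|Y_j|^2/\rho_j\le|Z_j|+|Y_j|^2/\rho_j$. Hence $\sum_j\rho_j\le(5\chi+1)\mathcal E\le6\chi\mathcal E$. ∎

The next lemma is the reason for allowing arbitrarily many columns.

**Lemma 6 (quadratic estimate).** If $(I+A)z=v$, then $\|z^2\|_A\le4\|v\|_A^2$.

*Proof.* We may assume $v\ne0$. Fix a test matrix $Z$, with associated $Y,\rho,\mathcal E$, and let $V=\sum_j\rho_jz_j^2$. For $\lambda>0$ define
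$$\eta=\lambda\rho z,\qquad\zeta=(I+A^\top)^{-1}\eta .$$

Append $\zeta$ to $Z$ as a new column. The test matrix $Z'=[Z\ \ \zeta]$ has $Y'=[Y\ \ \eta]$, so $\rho'_j\ge\rho_j$ and $\rho'_j\ge|\zeta_j|$. If $\rho_j=0$, then $Y'_j=0$. Hence
$$\mathcal E'\le\sum_{j:\rho_j>0}\frac{|Y_j|^2+\lambda^2\rho_j^2z_j^2}{\rho_j}=\mathcal E+\lambda^2V .$$

Applying the definition of $\|v\|_A$ to $Z'$, we get
$$\lambda V=\eta^\top z=\zeta^\top(I+A)z=\zeta^\top v\le\sum_j|v_j|\rho_j'\le\|v\|_A\,(\mathcal E+\lambda^2V).$$
The choice $\lambda=1/(2\|v\|_A)$ gives $V\le4\|v\|_A^2\,\mathcal E$. Now take the supremum over $Z$. ∎

**Lemma 7 (stability).** Suppose $\|h^2\|_A\le\epsilon^2$, where $\epsilon=1/28$. Let $U=\operatorname{diag}(\mathbf 1+h)$ and $A'=UAU$. Then $\|v\|_{A'}\le2\|v\|_A$ for every $v$.

*Proof.* By Lemma 5, $\|h\|_\infty\le\epsilon$. So $u_j=1+h_j$ is positive, and
$$|u_j^{-1}-1|\le1.1|h_j|,\qquad|u_j-u_j^{-1}|\le2.1|h_j|,\qquad|1-u_j^{-2}|\le3|h_j| .$$

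Let $Z'$ be a test matrix, with $Y',\rho',\mathcal E'$ defined using $A'$. Put $Z=UZ'$, with $Y,\rho,\mathcal E$ defined using $A$. Since $A^\top Z=U^{-1}(Y'-Z')$, we have
$$Z_j=u_jZ_j',\qquad Y_j=u_j^{-1}Y_j'+(u_j-u_j^{-1})Z_j'=u_j^{-1}Y'_j+(1-u_j^{-2})Z_j . \tag{6}$$

The $2\times2$ matrix that takes $(Z'_j,Y'_j)$ to $(Z_j,Y_j)$ differs from the identity by at most $\epsilon\sqrt{1+1.1^2+2.1^2}\le3\epsilon$ in Frobenius norm. Thus
$$(1-3\epsilon)\rho_j'\le\rho_j\le(1+3\epsilon)\rho'_j .$$

Apply Minkowski's inequality to the last expression in (6), and use $|Z_j|\le\rho_j$:
$$\sqrt{\mathcal E}\le\frac{\sqrt{\mathcal E'}}{(1-\epsilon)\sqrt{1-3\epsilon}}+3\Big(\sum_jh_j^2\rho_j\Big)^{1/2}.$$
By hypothesis, the last term is at most $3\epsilon\sqrt{\mathcal E}$. Hence $\mathcal E\le(1-\epsilon)^{-2}(1-3\epsilon)^{-3}\mathcal E'$, and
$$\sum_j|v_j|\rho_j'\le\frac{\|v\|_A\,\mathcal E}{1-3\epsilon}\le\frac{\|v\|_A\,\mathcal E'}{(1-\epsilon)^2(1-3\epsilon)^4}\le\frac{\|v\|_A\,\mathcal E'}{1-14\epsilon}=2\|v\|_A\,\mathcal E'. \qquad ∎$$

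## 4. Proof of Theorem 2

For $x>0$ and $\mu>0$, let $A(x,\mu)=XMX/\mu$, where $X=\operatorname{diag}(x)$. Then $\chi(A(x,\mu))=\chi$. We show by induction that every iterate is strictly feasible and satisfies
$$\|\mathbf 1-xs/\mu\|_{A(x,\mu)}\le\frac1{200}. \tag{7}$$
By Lemma 5, (7) holds at the start and implies the claimed $\ell_\infty$ bound. Suppose it holds at $(x,s,\mu)$.

**Decreasing $\mu$.** Put $\mu'=\mu/(1+\delta)$, $A=A(x,\mu')$ and $e=\mathbf 1-xs/\mu'$. The matrix $A$ arises from $A(x,\mu)$ as in Lemma 7, with $h=(\sqrt{1+\delta}-1)\mathbf 1$. That lemma applies because
$$\|h^2\|_{A(x,\mu)}\le6\chi\delta^2\le\delta/200\le28^{-2}.$$
Since $e=(1+\delta)(\mathbf 1-xs/\mu)-\delta\mathbf 1$, Lemmas 7 and 5 give
$$\|e\|_A\le\frac{2(1+\delta)}{200}+6\chi\delta\le\frac{3+2\delta}{200}\le\frac1{66}. \tag{8}$$

**The Newton step.** In terms of $z=\Delta x/x$, the Newton system with target $\mu'$ is
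$$(I+A)z=e+\iota\,ez. \tag{9}$$
Here $\iota=1$ for (3), and $\iota=0$ for the version in [MVV].

Since $\|e\|_\infty<1$, the matrix of this system has the form $D^{-2}+A=D^{-1}(I+DAD)D^{-1}$ with $D$ positive diagonal. So the system has a unique solution.

Let $\sigma=\|z^2\|_A^{1/2}$. Lemma 5 gives $\|z\|_\infty\le\sigma<\infty$. By Lemma 6, (4) and (8),
$$\sigma\le2\|e+\iota ez\|_A\le\frac{1+\sigma}{33},\qquad\text{so}\qquad\sigma\le\frac1{32}.$$

**The new error.** Let $(x',s')$ be the new pair. By (9),
$$\frac{x's'}{\mu'}=(\mathbf 1+z)(\mathbf 1-e+Az)=(\mathbf 1+z)(\mathbf 1-z+\iota ez).$$
So $e'=\mathbf 1-x's'/\mu'$ equals $z^2-\iota\,ez(\mathbf 1+z)$, and
$$\|e'\|_A\le\sigma^2+\frac{\sigma(1+\sigma)}{66}\le\frac{3}{2048}.$$

The matrix $A(x',\mu')$ arises from $A$ as in Lemma 7 with $h=z$, and $\sigma\le1/28$. Therefore
$$\|e'\|_{A(x',\mu')}\le\frac3{1024}<\frac1{200}.$$
Also $x'=x(\mathbf 1+z)>0$, $x's'=\mu'(\mathbf 1-e')>0$ and $s'=Mx'+q$. This completes the induction.

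**The segments.** The entries of $x'/x$ lie in $[\frac{31}{32},\frac{33}{32}]$, and those of $x's'/(xs)$ lie in $[0.98,1.02]$. So every coordinate of $x$ and $s$ changes by a factor in $[0.9,1.1]$. Along the segment, all products $x_is_i$ therefore lie in $[0.8\mu,1.3\mu]$. Hence the segment lies in $\mathcal N(\frac12,2)$.

The last assertion of the theorem follows from Lemma 4. ∎

## 5. Proof of Theorem 1

We prove the stronger bound of $O(\chi(M)L)$ solves. Theorem 1 then follows from Lemma 4. As usual, $L$ counts all entries of $M$ and $q$, so $L\ge n^2$.

### 5.1 A central starting point

By Cramer's rule, we can choose a positive integer $R=2^{O(L)}$ that bounds every coordinate of every vertex of
$$\mathcal F=\{(x,s)\ge0:s=Mx+q\}.$$
Choose a positive integer $S=2^{O(L)}$ with $S\ge3\|RM\mathbf 1+q\|_\infty$. Define
$$\widehat M=\begin{pmatrix}M&I\\-I&0\end{pmatrix},\qquad\hat q=\begin{pmatrix}q\\2R\mathbf 1\end{pmatrix},\qquad\hat x^0=\begin{pmatrix}R\mathbf 1\\S\mathbf 1\end{pmatrix},\qquad\hat s^0=\begin{pmatrix}S\mathbf 1+RM\mathbf 1+q\\R\mathbf 1\end{pmatrix}.$$
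The pair $(\hat x^0,\hat s^0)$ is strictly feasible for $\mathrm{LCP}(\widehat M,\hat q)$. The entries of $w=\hat x^0\hat s^0$ lie in $[\frac23RS,\frac43RS]$.

Let $W=\operatorname{diag}(w)$. We run the short-step method on the equivalent problem $\mathrm{LCP}(W^{-1}\widehat M,W^{-1}\hat q)$, whose variables are $(\hat x,W^{-1}\hat s)$. For this problem the starting point is exactly central, with $\mu=1$.

**Lemma 8.** $\chi(W^{-1}\widehat M)\le4\chi(M)$.

*Proof.* Scale $\widehat M$ on both sides by a positive diagonal matrix $\operatorname{diag}(D,\tilde D)$, and put $E=D\tilde D$. The system defining $\chi(\widehat M)$ is
$$(I+DMD)u+E\tilde u=b,\qquad\tilde u-Eu=\tilde b,$$
where $\|b\|_\infty,\|\tilde b\|_\infty\le1$. Put $F=(I+E^2)^{1/2}$. Eliminating $\tilde u$ gives
$$(I+F^{-1}DMDF^{-1})\,Fu=F^{-1}(b-E\tilde b).$$
The entries of the right side are at most $\sqrt2$ in absolute value. So the solution exists, is unique, and satisfies $\|Fu\|_\infty\le\sqrt2\chi(M)$. Since $F_{ii}\ge\max\{1,E_{ii}\}$ and $\tilde u=\tilde b+Eu$, we get $\chi(\widehat M)\le1+\sqrt2\chi(M)$.

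Next, for a positive diagonal $G$ and $G'=GW^{-1/2}$,
$$I+GW^{-1}\widehat MG=W^{-1/2}(I+G'\widehat MG')W^{1/2}.$$
The entries of $w$ are within a factor $2$ of each other. Hence $\chi(W^{-1}\widehat M)\le\sqrt2\chi(\widehat M)\le4\chi(M)$. ∎

### 5.2 Following the path

Let $\widehat{\mathcal F}\subseteq\mathbb R^{4n}$ be the feasible polyhedron of the unscaled problem $\mathrm{LCP}(\widehat M,\hat q)$. There is a computable $\tau=2^{-O(L)}$, with $0<\tau\le1$, such that every nonzero coordinate of a vertex of $\widehat{\mathcal F}$ is at least $\tau$. Indeed, by Cramer's rule such a coordinate is a ratio of two determinants. The denominator is a minor of $[-\widehat M\ \ I]$, so its absolute value is at most $2^{O(L)}$. The numerator is a nonzero integer multiple of $1/Q$, where $Q\le2^L$ is the product of the denominators of the entries of $M$ and $q$.

For $\delta=\frac12,\frac14,\frac18,\dots$ in turn, run the short-step method from the starting point until
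$$\mu\le\frac{\tau^2}{32n^2\|w\|_\infty}.$$
Abort a run if a Newton system is singular, if an iterate is not strictly feasible, or if $\hat x_i\hat s_i\ge2\mu w_i$ for some $i$ at an iterate. Stop after the first run that is not aborted.

A run uses $O(L/\delta)$ solves. By Theorem 2 and Lemma 8, no run with $\delta\le1/(4800\chi(M))$ is aborted. Summing the geometric series gives $O(\chi(M)L)$ solves in total.

The successful run returns a point $p=(\hat x,\hat s)\in\widehat{\mathcal F}$ with $\hat x_i\hat s_i<(\tau/(4n))^2$ for all $i$.

### 5.3 Rounding

Let $J=\{j:p_j<\tau/(4n)\}$. This set contains at least one coordinate from each complementary pair, and $\sum_{j\in J}p_j<\tau$. Keep $J$ fixed from now on.

While $p$ is not a vertex, find a nonzero $d\in\ker[-\widehat M\ \ I]$ whose support lies in that of $p$. Choose its sign so that $\sum_{j\in J}d_j\le0$ and $d$ has a negative entry. This is possible: a negative sum forces a negative entry, and a zero sum allows either sign. Move $p$ along $d$ until another coordinate becomes zero.

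After at most $4n$ moves, costing $O(n)=O(L)$ solves, we reach a vertex with $\sum_{j\in J}p_j<\tau$. All its coordinates in $J$ must vanish. So it solves $\mathrm{LCP}(\widehat M,\hat q)$.

### 5.4 Returning to the original problem

Write this solution as $\hat x=(x,y)$ and $\hat s=(s,t)$. If $y=0$, then $(x,s)$ solves $\mathrm{LCP}(M,q)$, and we return it. Otherwise we report that there is no solution.

To justify the report, suppose that $\mathrm{LCP}(M,q)$ has a solution. Its solution set is a union of faces of the pointed polyhedron $\mathcal F$, so it has a vertex solution $(\bar x,\bar s)$. Put $\bar t=2R\mathbf 1-\bar x>0$ and $\xi=x-\bar x$. Then $s-\bar s=M\xi+y$ and $t-\bar t=-\xi$. Complementarity gives
$$\xi_i(M\xi+y)_i=-x_i\bar s_i-\bar x_is_i\le0,\qquad-\xi_iy_i=-\bar t_iy_i .$$
Adding these, $\xi_i(M\xi)_i\le-\bar t_iy_i\le0$ for every $i$. By (1), $\xi^\top M\xi\ge0$, which forces $y=0$. This proves Theorem 1. ∎

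### 5.5 An example where $\chi$ is much smaller

Discounted turn-based stochastic games with $n$ states, two actions per state and discount factor $\gamma<1$ reduce to LCPs with $P$-matrices of the form
$$M=\Sigma(I-\gamma P_1)(I-\gamma P_2)^{-1}\Sigma$$
[JS, HI]. Here $P_1,P_2$ are row-stochastic and $\Sigma$ is diagonal with entries $\pm1$. For these LCPs, [MVV] obtain $O(n^{13/8}L/(1-\gamma))$ solves.

**Corollary 9.** These matrices satisfy $\chi(M)\le1+1/(1-\gamma)$. Hence the algorithm above uses $O(L/(1-\gamma))$ solves.

*Proof.* The signs do not affect $\chi$, so take $\Sigma=I$. Let $D=\operatorname{diag}(d)$ and $(I+DMD)u=b$ with $\|b\|_\infty\le1$. Put $v=(I-\gamma P_2)^{-1}Du$. Then
$$u=D^{-1}(I-\gamma P_2)v,\qquad b-u=D(I-\gamma P_1)v .$$
Add these equations at an index $i$ maximizing $|v_i|$. This gives $1\ge(d_i+d_i^{-1})(1-\gamma)\|v\|_\infty$, so $2\|v\|_\infty\le1/(1-\gamma)$.

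If $d_j\ge1$, the first equation gives $|u_j|\le2\|v\|_\infty$. If $d_j<1$, the second gives $|u_j|\le1+2\|v\|_\infty$. ∎

This improves the interior point bound for these games. We do not claim that it improves on specialized algorithms, such as strategy iteration [HMZ] or the recent quasipolynomial algorithm of [SF].

## 6. Proof of Theorem 3

The instance sums many identical coordinates and amplifies the sum. It then folds the result repeatedly by maps close to $u\mapsto|u|-c$. Each fold doubles the number of oscillations along the path. The contributions of the folds to $x^\top Mx$ telescope, so only the amplification affects the handicap.

### 6.1 The instance

Set
$$m=\lfloor\log_2(\Lambda/10)\rfloor\ge2,\qquad N=n-mT\ge n/2,\qquad r=\sqrt\theta/15 .$$
For integers $t$, put
$$\mu_t=r^{2t},\qquad\varepsilon_t=2\sqrt{\Theta\mu_t},\qquad H_t=2^m\varepsilon_t .$$

The first $N$ coordinates are *sources*, with equations $s_i=x_i$. Define
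$$u_0=\frac{\sqrt{n(1+\kappa)}}N\sum_{i=1}^Nx_i .$$

The remaining coordinates are indexed by pairs $(t,j)$ with $0\le t<T$ and $1\le j\le m$, in lexicographic order. Use the abbreviations
$$d_{t,j}=x_{t,j}-s_{t,j},\qquad y_{t,j}=x_{t,j}+s_{t,j},\qquad u_{t+1}=u_t-2\sum_{j=1}^ms_{t,j}.$$
The remaining equations of the LCP are
$$d_{t,1}=3H_t-u_t,\qquad d_{t,j+1}=y_{t,j}-2^{m-j}\varepsilon_t\quad(1\le j<m). \tag{10}$$

Each equation expresses $s_{t,j}$ as $x_{t,j}$ plus an affine function of earlier variables. Substitution therefore gives $s=Mx+q$ with $M$ unit lower triangular. Solving $x_is_i=\mu$ one coordinate at a time shows that the central path exists for every $\mu>0$.

### 6.2 The handicap

Let $x\in\mathbb R^n$ be arbitrary and let $s=Mx$. Then (10) holds with the constants removed, so $d_{t,1}=-u_t$ and $d_{t,j+1}=y_{t,j}$. Since $y_{t,j}=d_{t,j}+2s_{t,j}$, it follows that $y_{t,m}=-u_{t+1}$. Hence
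$$4\sum_{t,j}x_{t,j}s_{t,j}=\sum_{t,j}(y_{t,j}^2-d_{t,j}^2)=u_T^2-u_0^2\ge-u_0^2 .$$

Let $P=\sum_{i\le N}x_i^2$. By Cauchy–Schwarz and $N\ge n/2$, we have $u_0^2\le2(1+\kappa)P$. So
$$x^\top Mx\ge P-\tfrac12(1+\kappa)P\ge-4\kappa P .$$
The sources alone contribute $P$ to the sum of positive terms in (1). Thus $M\in P_*(\kappa)$.

### 6.3 The input of each block sweeps a long interval

**Claim.** Let $0\le t<T$. At every point of $\mathcal N(\theta,\Theta)$:

- if $\bar\mu=\mu_t$, then $u_t\ge4H_t$;
- if $\bar\mu=\mu_{t+1}$, then $u_t\le H_t$.

*Proof.* Each source satisfies $x_i\ge\sqrt{\theta\bar\mu}$. Also $\sum_{i\le N}x_i\le\sqrt{Nn\bar\mu}\le N\sqrt{2\bar\mu}$. Therefore
$$\Lambda\sqrt{\Theta\bar\mu}\le u_0\le\Lambda\sqrt{2\Theta\bar\mu/\theta}.$$
Since $10\cdot2^m\le\Lambda<20\cdot2^m$, for every integer $\ell$ we have
$$\bar\mu=\mu_\ell\quad\Longrightarrow\quad5H_\ell\le u_0\le10\sqrt{2/\theta}\,H_\ell\le H_{\ell-1}. \tag{11}$$
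Because $s>0$, we have $u_0\ge u_1\ge\cdots$. So (11) with $\ell=t+1$ proves the second assertion.

Now let $\bar\mu=\mu_t$, and consider an earlier block $\ell<t$. By (11), $u_\ell\le u_0\le H_{t-1}\le H_\ell$, so $d_{\ell,1}\ge2H_\ell$. Using $y_{\ell,j}\ge d_{\ell,j}$ in (10), we get for every $j$
$$x_{\ell,j}\ge d_{\ell,j}\ge2H_\ell-(2^m-2)\varepsilon_\ell\ge H_\ell .$$
Hence $s_{\ell,j}\le\Theta\mu_t/H_\ell$. Since $r\le\frac12$, we have $\sum_{0\le\ell<t}1/H_\ell\le1/H_t$. It follows that
$$u_0-u_t\le\frac{2m\Theta\mu_t}{H_t}=\frac{m}{2\cdot4^m}H_t\le H_t .$$
Together with $u_0\ge5H_t$, this proves the first assertion. ∎

### 6.4 Counting segments

Parametrize a polygonal path as in the theorem, linearly on each segment. For $0\le t\le T$, let $\omega_t$ be the last time at which $\bar\mu=\mu_t$. By continuity these times exist and increase with $t$. Moreover $\bar\mu\le\mu_t$ on $[\omega_t,\omega_{t+1}]$.

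Fix $t<T$. On $[\omega_t,\omega_{t+1}]$ we have $y_{t,j}^2=d_{t,j}^2+4x_{t,j}s_{t,j}$ and $0<4x_{t,j}s_{t,j}\le\varepsilon_t^2$. Hence
$$|d_{t,j}|\le y_{t,j}\le\sqrt{d_{t,j}^2+\varepsilon_t^2}. \tag{12}$$

Put $a_j=(2^{m-j+1}-1)\varepsilon_t$, which is positive for $1\le j\le m$. We show by induction on $j$ that there are $2^{j-1}+1$ increasing times in $[\omega_t,\omega_{t+1}]$ at which $d_{t,j}$ alternates in sign and has absolute value at least $a_j$.

For $j=1$, take the two endpoints. By the Claim, $d_{t,1}\le-H_t$ at the first and $d_{t,1}\ge2H_t$ at the second, and $a_1<H_t$.

Suppose the statement holds for some $j<m$. At each of the $2^{j-1}+1$ given times, (10) and (12) give
$$d_{t,j+1}\ge a_j-2^{m-j}\varepsilon_t=a_{j+1}.$$
Between any two consecutive given times there is a time at which $d_{t,j}=0$. At that time
$$d_{t,j+1}\le\varepsilon_t-2^{m-j}\varepsilon_t=-a_{j+1}.$$
Together these are $2^j+1$ times with the required property, which completes the induction.

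Thus $d_{t,m}$ alternates in sign at $2^{m-1}+1$ times in $[\omega_t,\omega_{t+1}]$. It is a linear function of $(x,s)$, so it is monotone on each segment. The path therefore has at least
$$2^{m-1}-1\ge2^{m-2}>\Lambda/80$$
breakpoints in the open interval $(\omega_t,\omega_{t+1})$. These $T$ intervals are disjoint, so the path has at least $T\Lambda/80$ segments. ∎

## References

[ABGJ] X. Allamigeon, P. Benchimol, S. Gaubert, M. Joswig. Log-barrier interior point methods are not strongly polynomial. *SIAM J. Appl. Algebra Geom.* 2 (2018).

[BN] A. Ben-Tal, A. Nemirovski. On polyhedral approximations of the second-order cone. *Math. Oper. Res.* 26 (2001).

[DNT] A. Deza, E. Nematollahi, T. Terlaky. How good are interior point methods? Klee–Minty cubes tighten iteration-complexity bounds. *Math. Program.* 113 (2008).

[EV] M. E.-Nagy, L. A. Végh. Handicap reduction for linear complementarity problems. arXiv:2605.10701 (2026).

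[GW] M. X. Goemans, D. P. Williamson. Improved approximation algorithms for maximum cut and satisfiability problems using semidefinite programming. *J. ACM* 42 (1995).

[HI] T. D. Hansen, R. Ibsen-Jensen. The complexity of interior point methods for solving discounted turn-based stochastic games. *CiE* 2013.

[HMZ] T. D. Hansen, P. B. Miltersen, U. Zwick. Strategy iteration is strongly polynomial for 2-player turn-based stochastic games with a constant discount factor. *J. ACM* 60 (2013).

[JS] M. Jurdziński, R. Savani. A simple P-matrix linear complementarity problem for discounted games. *CiE* 2008.

[KMNY] M. Kojima, N. Megiddo, T. Noma, A. Yoshise. *A Unified Approach to Interior Point Algorithms for Linear Complementarity Problems.* LNCS 538, Springer, 1991.

[Mi] J. Miao. A quadratically convergent $O((\kappa+1)\sqrt nL)$-iteration algorithm for the $P_*(\kappa)$-matrix linear complementarity problem. *Math. Program.* 69 (1995).

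[MT] M. Mut, T. Terlaky. A tight iteration-complexity upper bound for the MTY predictor-corrector algorithm via redundant Klee–Minty cubes. Optimization Online, 2014.

[MVV] H. Ma, L. A. Végh, A. Vladu. Newton steps are faster for linear complementarity problems. arXiv:2611.07815 (2026).

[PL] F. A. Potra, X. Liu. Predictor-corrector methods for sufficient linear complementarity problems in a wide neighborhood of the central path. *Optim. Methods Softw.* 20 (2005).

[SF] A. Soleymani, G. Farina. A quasipolynomial algorithm for $\ell_\infty$ contractions. arXiv:2610.30122 (2026).

[Va] H. Väliaho. $P_*$-matrices are just sufficient. *Linear Algebra Appl.* 239 (1996).
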